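\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Kk}{\mathcal K}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}

\title{$\Delta$-Wings and Pitchforks as Singularity Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $\Delta$-wing, and every pitchfork of width greater than $\pi$, is a blowup at the first singular time of a mean curvature flow of smoothly immersed spheres in $\mathbf R^3$. This answers questions of Hoffman-Mart\'in-White. Hence every complete graphical translator is a singularity model, and a translator that is a singularity model need not be convex. The proof uses a Huygens principle for grim reaper folds, a uniqueness theorem for ancient flows, and degree theory.
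\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A {\bf translator} is a surface $M\subset\RR^3$ for which $M-t\ee_3$ moves by mean curvature. Translators are studied largely because they might model singularities. Let $\Sigma_t$ be a smooth mean curvature flow of closed immersed surfaces with first singular time $T$. A {\bf blowup} of the flow is a smooth limit of flows
\[
 s\mapsto \lambda_i\,(\Sigma_{t_i+\lambda_i^{-2}s}-p_i),\qquad t_i\to T,\quad \lambda_i\to\infty .
\]
We say that $M$ is a blowup if the flow $s\mapsto M-s\ee_3$ is one.

Two classes of translators are completely known. The complete graphical translators are the bowl, the (tilted) grim reapers, and the {\bf $\Delta$-wings}, which are strictly convex graphs over strips of width $w>\pi$ \cite{HIMW,SX}. The semigraphical translators were classified by Mart\'in-S\'aez-Tsiamis-White \cite{MSTW}. Among those, only the {\bf pitchforks} have both finite entropy and finite genus. There is one pitchfork for each width $w\ge\pi$. It is simply connected, and its mean curvature changes sign.

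Hoffman-Mart\'in-White \cite[\S2]{HMW} pointed out that the bowl and the grim reaper were the only translators known to be blowups. They asked whether any $\Delta$-wing or pitchfork is one. The question is raised again for pitchforks in \cite{MSTW}, and for general translators in \cite{DDN}. We prove

\begin{theorem}\label{main}
Let $M$ be a $\Delta$-wing or a pitchfork of width $w>\pi$, translated to contain the origin. There is a smooth mean curvature flow $\Sigma_t$, $t\in[t_0,0)$, of immersed spheres in $\RR^3$, and there are points $p(t)\to0$ and numbers $\lambda(t)$ comparable to $|t|^{-4/5}$, such that
\[
 \lambda(t)\,\bigl(\Sigma_{t+\lambda(t)^{-2}s}-p(t)\bigr)\to M-s\ee_3 \qquad\text{as } t\to0 .
\]
The convergence is smooth, with multiplicity one, on compact subsets of $\RR^3\times\RR$. Furthermore,
\begin{enumerate}[\upshape(i)]
\item the origin is the only singular point at time $0$,
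\item $\max_{\Sigma_t}|A|$ is comparable to $|t|^{-4/5}$, and
\item the tangent flow at the origin is a plane, with multiplicity $2$ for a $\Delta$-wing and multiplicity $3$ for a pitchfork.
\end{enumerate}
\end{theorem}

\begin{corollary}
Every complete graphical translator in $\RR^3$ is a blowup. A semigraphical translator other than the pitchfork of width $\pi$ is a blowup if and only if it is a pitchfork.
\end{corollary}

Indeed, the bowl arises at degenerate neckpinches \cite{AV97}, and the grim reaper arises from surfaces of revolution \cite[\S2]{HMW}. Up to similarity, a tilted grim reaper defines the same flow as an untilted one. The other semigraphical translators are excluded by their entropy or their genus \cite[\S1]{MSTW}. Our method does not reach the pitchfork of width exactly $\pi$, and that case remains open.

The surfaces in Theorem~\ref{main} cannot be embedded, by the multiplicity one theorem of Bamler-Kleiner \cite{BK}. To our knowledge, the pitchforks are the first non-convex translators shown to be blowups in $\RR^3$. For the realization of shrinkers as tangent flows, see \cite{CLSZ} and the references there.

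Here is the geometry behind the proof. Near the origin, $\Sigma_t$ consists of two or three almost horizontal sheets. They cross each other at distance about $|t|^{1/2}$ from the origin. Further out, consecutive sheets are separated by a gap $\pi P(x)$, where $P$ is a positive quartic form on $\RR^2$. At distance about $|t|^{1/5}$, the sheets are joined in pairs along two folds with grim reaper cross-sections. A grim reaper of width $\pi P$ has speed $1/P$, so the folds move like wave fronts for the metric $P^2|dx|^2$. The two fronts meet at a corner, and $M$ sits at that corner. We choose $P$ to make the corner angle the one prescribed by $M$, and to make it stable.

Finitely many conditions are needed for the corner to arrive at the origin just as the sheets become tangent there. We arrange them by a degree argument. The main difficulty is to control the corner through infinitely many scales, although we know its position only up to errors much larger than its size. For this we prove an approximate Huygens principle with summable errors (\S\ref{huygens-section}). It shows that the fronts are almost straight at all scales down to their thickness. That is enough to identify the blowups (\S\ref{blowup-section}).

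Several ideas come from earlier work. Sheets governed by the heat equation and closed off by grim reapers appear in the analysis of cusps in curve shortening by Angenent-Vel\'azquez \cite{AV95}; see also \cite{A+}. Translators at the corners of grim reaper fronts appear in the ancient convex flows of Bourni-Langford-Tinaglia \cite{BLT}. Selecting initial data by a topological argument is as in Vel\'azquez \cite{V}. The passage to a Hamilton-Jacobi equation and the sliding argument in \S\ref{blowup-section} are modeled on the theory of reaction-diffusion fronts \cite{BH,W}. To recognize the pitchfork, we adapt the count of ends of nodal sets in \cite{HIMW,MSTW}.

\section{A Localized Maximum Principle}

From now on we write points of $\RR^3$ as $(x,y)$, with $x=(x_1,x_2)\in\RR^2$ and $y\in\RR$. We call $y$ the {\bf height}, and we let $\nu_3$ be the $y$-component of the unit normal $\nu$. The symbol $B$ denotes discs in $\RR^2$.

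\begin{lemma}\label{cone-lemma}
Let $0<v\le1$. Let $N_t$, $t\in[t_1-s,t_1]$, be a mean curvature flow of bounded height that is properly immersed, without boundary, over the discs $B(x_0,d+v(t_1-t))$. Suppose that $f\le A_0$ and $(\partial_t-\Delta)f\le A_1$ on the flow, and that $f\le A_2$ at time $t_1-s$, where $A_i\ge0$. Then at time $t_1$, at the points over $x_0$,
\[
 f\le A_2+A_1s+4A_0e^{-vd/2}.
\]
\end{lemma}

\begin{proof}
Let
\[
 b=\sum_{i=1,2}\sum_{\pm}\exp\Bigl(\tfrac v2\bigl(\pm\sqrt2\,(x-x_0)_i-d-v(t_1-t)\bigr)\Bigr).
\]
Since $(\partial_t-\Delta)x_i=0$ and $|\nabla x_i|\le1$, we have $(\partial_t-\Delta)b\ge0$. Also, $b\ge1$ over the boundaries of the discs. Thus $f\le A_2+A_1(t-t_1+s)+A_0b$.
\end{proof}

\section{The Shape of $\Delta$-Wings and Pitchforks}

Fix $M$ as in Theorem~\ref{main}, and write $w=\pi/\cos\alpha$ with $0<\alpha<\pi/2$. We dilate $M$ by $\cos\alpha$ and apply an isometry, so that $M$ lies in a horizontal slab centered at $y=0$ and
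\[
 M_t=M-\frac{t}{\cos\alpha}\,\ee_1
\]
is a mean curvature flow. Define $m$, heights $h_j$, and a vector $e$ by
\[
\begin{array}{llll}
\text{$\Delta$-wing:} & m=2, & (h_1,h_2)=(-\pi/2,\pi/2), & e=\ee_1,\\
\text{pitchfork:} & m=3, & (h_1,h_2,h_3)=(-\pi,0,\pi), & e=\ee_2 .
\end{array}
\]
Let $n_\pm=(\cos\alpha,\pm\sin\alpha)$, $\mu_+=h_m-\pi/2$, and $\mu_-=h_1+\pi/2$. For a unit vector $n\in\RR^2$, the {\bf fold}
\[
 G(n,\mu)=\{x\cdot n=\log\cos(y-\mu),\ |y-\mu|<\pi/2\}
\]
is a grim reaper surface that moves with velocity $-n$. The {\bf crest} of a surface is the set $\{\nu_3=0\}$.

\begin{lemma}\label{shape}
After a reflection if necessary, $M$ has the following properties.
\begin{enumerate}[\upshape(1)]
\item $M$ has bounded curvature, lies in $\{h_1<y<h_m\}$, and satisfies $\nu\cdot e>0$.
\item Outside a compact set, the crest consists of two curves, labeled $\pm$. Horizontal translates of $M$ along the curve $\pm$ converge smoothly to $G(n_\pm,\mu_\pm)$. If $m=3$, the limit also contains the plane $y=h_1$ (for $+$) or $y=h_3$ (for $-$).
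\item $|\nu_3|\to1$ as the distance from the crest tends to infinity. Away from the crest, $M$ consists of $m$ graphs $u_1<\dots<u_m$ over the wedge between the two curves, and of $m-2$ graphs over its complement.
\item At distance $d$ from the boundary of the wedge, $|u_j-h_j|\le Ce^{-cd}$.
\item Consider the two sheets joined along one of the curves $\pm$, together with the fold that joins them. On this part of $M$, at distance $d$ from the origin and from the other curve, $|y-\mu_\pm|\le\pi/2+Ce^{-cd}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this paragraph and the next we use the coordinates $(x,y,z)$ of the cited papers, in which the velocity is $-\ee_3$. A $\Delta$-wing is a strictly convex graph $z=u(x,y)$ over $\RR\times(-w/2,w/2)$. As $\zeta\to\pm\infty$, the functions $u(x+\zeta,y)-u(\zeta,0)$ converge smoothly to the two tilted grim reapers over that same strip \cite[Theorem 1.5]{SX}. This gives (1)--(3), and shows that $u_j\to h_j$ as $d\to\infty$.

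Half of a pitchfork is a graph $z=f(x,y)$ over $\RR\times(0,w)$, with $f(x,w)=-\infty$ and $f(x,0)=\pm\infty$ for $\pm x>0$. The other half is its rotation about the $z$-axis. We use the following facts from \cite[Theorem 12.1]{HMW}; see also \cite[\S3]{MSTW} and \cite[\S2]{GMM}.
\begin{itemize}
\item As $\zeta\to-\infty$, $f(x+\zeta,y)-f(\zeta,w/2)$ converges to a tilted grim reaper over $\RR\times(0,w)$. Moreover, $\partial f/\partial y$ converges, as an extended real function, up to the edges of the strip.
\item $\nu\to\ee_2$ as $x\to+\infty$.
\item For $w>\pi$, the pitchfork is a graph in the $x$-direction.
\end{itemize}
By the third fact and the strong maximum principle, the Jacobi field $\nu\cdot\ee_1$ never vanishes. Thus the pitchfork is stable and has bounded curvature, and $\partial f/\partial x>0$. Consider a divergent sequence of points of the graph. If $x$ stays bounded, then $y$ accumulates only at $0$ and $w$, and the limits of the corresponding translates are planes. If $x\to\pm\infty$, the limits are given by the first two facts. If $x\ge1$ and $z\to-\infty$, then $y\to w$, because $f(x,y)\ge f(1,y)$. Again we get (1)--(3), and $u_j\to h_j$ as $d\to\infty$.

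Finally, as time runs backward, the boundary of the wedge of $M_t$ recedes linearly from any point of the wedge. Apply Lemma~\ref{cone-lemma} to the functions $\pm y$, with $v$ small, on the part of $M_t$ in question. Letting $s\to\infty$ gives (4) and (5).
\end{proof}

\section{The Limiting Motion of the Folds}

Let $(r,\theta)$ be polar coordinates on $\RR^2$.

\begin{lemma}\label{valley}
There exist a positive quartic form $P(x)$, even in $x_2$, angles $0<\theta_0<\theta_\infty<\pi/4$, a sector $S_+=\{-\sigma\le\theta\le\theta_\infty+\sigma\}$ with $\sigma>0$ small, and a smooth function $\phi_+$ on $S_+\setminus\{0\}$, homogeneous of degree $5$, with the following properties.
\begin{enumerate}[\upshape(1)]
\item $N_+:=\nabla\phi_+/P$ is a unit vector field, and $N_+=n_+$ on $\{\theta=0\}$. The angle from $\partial_r$ to $N_+$ lies in $(-\pi,\pi)$ and has the sign of $\theta_0-\theta$. The function $\phi_+$ has the sign of $\theta_\infty-\theta$.
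\item The integral curves of $N_+$ are geodesics of $g=P^2|dx|^2$. Along each of them, the $g$-distance to the {\bf valley} $\{\theta=\theta_0\}$ tends to $0$.
\item There is a $\vartheta>0$ such that any geodesic ray in $S_+$ whose direction is everywhere within $\vartheta$ of $N_+$ is an integral curve of $N_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\eps_0>0$, let
\[
 P=|x|^4+\eps_0\,(x_2^2-|x|^2\sin^2\theta_0)^2=r^4p(\theta).
\]
Then $p'(\theta_0)=0<p''(\theta_0)$. Parametrize a geodesic by Euclidean arclength in the coordinates $(\log r,\theta)$, and let $\psi$ be its angle with $\partial_r$. Then
\[
 \dot\theta=\sin\psi,\qquad \dot\psi=-5\sin\psi+(p'/p)\cos\psi .
\]
The point $(\theta_0,0)$ is a saddle whose negative eigenvalue is less than $-5$. For $\eps_0=0$, the strong stable manifold of that point is $\psi=-5(\theta-\theta_0)$. Strong stable manifolds depend continuously on parameters. So for small $\eps_0$, the stable manifold contains a graph $\psi=b(\theta)$ that is $C^1$-close to this line for $|\theta-\theta_0|\le\pi/6$. By the intermediate value theorem, we can choose $\theta_0$ near $\alpha/5$ with $b(0)=\alpha$. Define $\theta_\infty$ by $b(\theta_\infty)=-\pi/2$, and let
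\[
 \phi_+=\tfrac15\,r^5p(\theta)\cos b(\theta).
\]
Invariance of the graph means that $b'\sin b=-5\sin b+(p'/p)\cos b$. Hence $\partial_\theta\phi_+=r^5p\sin b$, which proves (1). Along the stable manifold, $r^5|\theta-\theta_0|\to0$, which proves (2). An orbit with $|\psi-b(\theta)|\le\vartheta$ eventually stays in an $O(\vartheta)$-neighborhood of the saddle, and so lies on the stable manifold. This proves (3).
\end{proof}

Define $S_-$, $\phi_-$, $N_-$, and a second valley by reflection in the $x_1$-axis. The folds of our flow will be close to the curves $\{\phi_\pm=|t|\}$. These curves meet on the $x_1$-axis with normals $n_\pm$, and they are asymptotic to the rays $\theta=\pm\theta_\infty$. Let
\[
 L(t)=|t|^{1/5},
\]
and fix $\kappa>0$ such that $|x|\ge8\kappa L(t)$ on the curves. We also take $\vartheta$ small compared with $\alpha$ and $\pi/2-\alpha$.

To work {\bf in the units of} a point $x_0\neq0$ means to translate by $(-x_0,0)$ and dilate parabolically by $1/P(x_0)$. In those units, $|x_0|$ becomes
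\[
 \ell=|x_0|/P(x_0),
\]
which is comparable to $|x_0|^{-3}$.

\section{Standard Flows}\label{standard-section}

Fix a point $p_*\in M$ where the Gauss curvature is not zero, and translate $M$ horizontally so that $p_*$ lies over the origin. We call a piece of surface {\bf $\eta$-close} to another if it is a normal graph over it with $C^4$-norm less than $\eta$. We choose the remaining constants in this order:
\begin{itemize}
\item $\eta>0$ is small, depending on $M$ and $\vartheta$.
\item $K$ is so large that, outside $B(0,K)$, the crest of $M$ is almost radial, the intrinsic ball of radius $4$ about each crest point is $\eta/4$-close to a ball in a horizontal translate of $G(n_\pm,\mu_\pm)$, and $|\nu_3|>0.9$ off those balls.
\item $r_0>0$ is small.
\item $t_0<0$ is close to $0$.
\end{itemize}
Constants $c,C$ may depend on $\eta$ and $K$, except that in expressions $C\eta$ and $O(\eta)$ they depend only on $M$ and $P$. They never depend on $t_0$. Let $\Cc=B(0,r_0)\times(-1,1)$.

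\subsection{The initial surfaces}
The parameter is $a=(a_+,a_-,(a_{j,I}))$, where $1\le j\le m$ and $I$ is a multi-index with $|I|\le4$. It ranges over the box
\[
 |a_\pm|<\eta|t_0|,\qquad |a_{j,I}|<|t_0|^{9/10}.
\]
The curves $\{\phi_\pm+t_0=a_\pm\}$ meet at a point $q_0$. We use their parts that run from $q_0$ through the valleys to infinity. Let
\[
 X=\frac{x-q_0}{P(q_0)},\qquad Y=\frac y{P(x)},\qquad R_0=|t_0|^{-1/10}.
\]

Over $|X|\le R_0$, take the surface $(X,Y)\in M$. Over $|X|\ge2R_0$, along the two curves, take the bent folds
\[
 d_\pm(x)=\log\cos(Y-\mu_\pm),\qquad d_\pm=(\phi_\pm+t_0-a_\pm)/P^2 .
\]
Where $-d_\pm$ is of order $|x|^{-1/4}$, cut off their exponentially small tails, so that the sheets become $Y=h_j$. Use these $m$ sheets over the rest of the region that is bounded by the curves and contains the origin. If $m=3$, complete the surface over the other region by one graph, with $h_1\le Y\le h_3$, that varies on the length scale $|x-q_0|$.

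In the annulus $R_0\le|X|\le2R_0$, Lemma~\ref{shape} shows that each wing of $M$ is $o(1)$-close to a bent fold, with $d_\pm$ replaced by a function whose $X$-gradient is $n_\pm+o(1)$. Here $o(1)\to0$ as $t_0\to0$. The two functions differ by $o(R_0)+O(R_0|a_\pm/t_0|)$. Interpolate between them with a cutoff function, and then interpolate between the corresponding nearby sheets.

Next, add $\sum_Ia_{j,I}x^I/I!$ to the height of the $j$th sheet over $B(0,4\kappa L(t_0))$, and cut this term off inside $B(0,5\kappa L(t_0))$. Over $B(0,2r_0)$ we now have an immersed disc. Its boundary is an embedded curve in the wall of the cylinder $2\Cc$. Close it up with an embedded disc outside $2\Cc$.

The result is an immersed sphere $\Sigma^a$ that depends continuously on $a$. By construction and Lemma~\ref{shape}, it has the following properties.

\begin{enumerate}[\upshape(I1)]
\item As $t_0\to0$, $\Sigma^a$ converges smoothly away from the origin, uniformly in $a$, to a fixed surface $\Sigma_*$.
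\item Outside a disc of radius $o(L(t_0))$ about $q_0$, the crest in $\Cc$ lies over the curves $\{\phi_\pm+t_0=a_\pm\}$. The height estimates of Lemma~\ref{heights} below hold on $\Sigma^a$.
\item Suppose that $t_0\to0$, $a_\pm=o(|t_0|)$, and $\kappa L(t_0)\le|x_i|\to0$. Then every limit of $\Sigma^a$ in the units of $x_i$ is one of the following: a horizontal translate of $M$; a horizontal translate of $G(\lim N_\pm(x_i),\mu_\pm)$, together with a horizontal plane if $m=3$; or a possibly empty union of horizontal planes.
\end{enumerate}

In the units of $x$, the surface $\Sigma_*$ approaches folds and planes as $x\to0$. So we can choose $r_0$ such that $\Sigma_*$ satisfies the curvature, closeness and slope conditions in (S1), (S3) and (S4) below, with room to spare.

\subsection{The conditions}
Let $\Sigma_t$ be the mean curvature flow with $\Sigma_{t_0}=\Sigma^a$. Let $C_0=4\sup_M|A|$, and let $C_1$ be four times the supremum of $|A|$ on $\Sigma_*\setminus\frac12\Cc$. Consider the following conditions at a time $t<0$.

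\begin{enumerate}[\upshape(S1)]
\item In $\Cc$, we have $|y|<1/2$ and $P(x)|A|<C_0$. Outside $\frac12\Cc$, we have $|A|<C_1$.
\item There is a point $q=q(t)$, the {\bf corner}, such that in the units of $q$ the part of $\Sigma_t\cap\Cc$ over $B(0,2K)$ is $\eta$-close to $M$. Its point near $p_*$ with normal $\nu(p_*)$ lies over the origin.
\item Off the disc $B(q,KP(q))$, the crest of $\Sigma_t\cap\Cc$ consists of two arcs. They project to arcs $\Gamma_\pm(t)$ in the interiors of $S_\pm$, which join that disc to $\partial B(0,r_0)$. In the units of any $x\in\Gamma_\pm(t)$, the intrinsic ball of radius $4$ about the crest point over $x$ is $\eta$-close to a ball in $G(N_\pm(x),\mu_\pm)$. The arc $\Gamma_\pm(t)$ crosses its valley at one point $x$, and
\[
 \omega_\pm(t):=\phi_\pm(x)+t\quad\text{satisfies}\quad|\omega_\pm(t)|<\eta|t| .
\]
\item Outside the pieces described in (S2) and (S3), $|\nu_3|>1/2$ on $\Sigma_t\cap\Cc$.
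\end{enumerate}

Suppose that these hold on a time interval starting at $t_0$. By (S1), (I1) and local derivative estimates, $\Sigma_t$ is smoothly close to $\Sigma_*$ outside any given neighborhood of the origin, once $t_0$ is close enough to $0$.

By (S3), the time $\tau_\pm(x)$ at which $\Gamma_\pm$ passes through $x$ satisfies
\begin{equation}\label{gradient}
 |\nabla\tau_\pm+\nabla\phi_\pm|\le C\eta P .
\end{equation}
By (S2) and the choice of $p_*$, the corner has velocity $(-\ee_1/\cos\alpha+O(\eta))/P$. So do the inner endpoints of $\Gamma_\pm$. Integrating along $\Gamma_\pm(t)$ from the valley gives $|\phi_\pm+t|\le C\eta|x|^5$ on $\Gamma_\pm(t)$. Hence $|q(t)|$ is comparable to $L(t)$, and the polar angle of $q(t)$ is $O(\eta)$.

Join $q(t)$ to the arcs $\Gamma_\pm(t)$ by segments. The resulting curve divides $B(0,r_0)$ into two regions. Let $\Omega(t)$ be the one that contains the origin, and let $\partial\Omega(t)$ denote the dividing curve. Then $\Omega(t)\supset B(0,7\kappa L(t))$. By (S4), projection to $\RR^2$ is a covering map away from $\partial\Omega(t)$. Thus, outside a collar of width $CP$, the surface consists of $m$ graphs $u_1,\dots,u_m$ over $\Omega(t)$ and of $m-2$ graphs over the other region. We label the sheets by their order near the corner. The {\bf finger} $+$ consists of the sheets $u_{m-1}$ and $u_m$ and the fold over $\Gamma_+$ that joins them. The finger $-$ is defined in the same way from $u_1$, $u_2$ and $\Gamma_-$.

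Locally, $\partial\Omega(t)$ is a Lipschitz graph that moves into $\Omega(t)$ at a speed comparable to $1/P$. Consequently, let $x\in\overline{\Omega(t)}$ with $\kappa L(t)\le|x|\le r_0/2$, and let $\Gamma$ be $\partial\Omega$, $\Gamma_+\cup\{q\}$, or $\Gamma_-\cup\{q\}$. Then for $t'\le t$,
\begin{equation}\label{recede}
 \dist(x,\Gamma(t'))\ge c\min\Bigl\{|x|,\ \dist(x,\Gamma(t))+\frac{t-t'}{P(x)}\Bigr\}-CP(x).
\end{equation}

The last condition is
\begin{enumerate}[\upshape(S5)]
\item[(S5)] The numbers $\omega_{j,I}(t):=D^I(u_j-h_jP)(0,t)$, $|I|\le4$, satisfy $|\omega_{j,I}(t)|<|t|^{9/10}$.
\end{enumerate}
Let $\omega=(\omega_+,\omega_-,(\omega_{j,I}))$. By construction, $\omega(t_0)=a$.

We call the flow {\bf standard} up to time $t_*$ if it is smooth and satisfies (S1)--(S5) on $[t_0,t_*]$, or on $[t_0,0)$ in case $t_*=0$. We call it {\bf tuned} if, in addition, $\omega(t_*)=0$ or $t_*=0$. In the latter case $\omega(t)\to0$ as $t\to0$.

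\section{Estimates for the Sheets}

The sheets stay smooth near the origin, because the time $|t|$ that remains is much smaller than $L(t)^2$.

\begin{lemma}\label{center}
In a standard flow, the $C^6$-norms of the $u_j$ on $B(0,2\kappa L(t))$ are at most $C$. Consequently, $|\omega_{j,I}'|\le C$, and on that disc
\begin{equation}\label{taylor}
 |u_j-h_jP|\le C\bigl(|t|^{9/10}+|x|^5\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $f_k=|\nabla^kA|^2$. The sheets have bounded slope over $B(0,6\kappa L)$, and initially they are polynomial over $B(0,4\kappa L)$. The interior estimates of \cite{EH} therefore give $f_k\le CL^{-2-2k}$ over $B(0,3\kappa L)$.

Choose $3\kappa>\kappa_0>\dots>\kappa_4>2\kappa$. Let $k\le4$, and suppose inductively that $f_0,\dots,f_{k-1}$ are bounded over $B(0,\kappa_kL)$. The standard evolution equations then give $(\partial_t-\Delta)f_k\le CL^{-2}(1+f_k)$ there. Let
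\[
 \chi=\bigl(1-|x|^2/(\kappa_kL)^2\bigr)_+^{20}.
\]
Since $L$ is decreasing, $(\partial_t-\Delta)\chi+2|\nabla\chi|^2/\chi\le CL^{-2}\chi^{9/10}$. Also,
\[
 \chi^{9/10}f_k=(\chi f_k)^{9/10}f_k^{1/10}\le CL^{-1}(1+\chi f_k).
\]
Thus at a spatial maximum, $\partial_t(\chi f_k)\le CL^{-3}(1+\chi f_k)$. Since $L^{-3}=|t|^{-3/5}$ is integrable, $\chi f_k\le C$. This completes the induction.

The bound on $\omega'_{j,I}$ now follows from the equation for $u_j$, and \eqref{taylor} follows from (S5) and Taylor's theorem.
\end{proof}

\begin{lemma}\label{heights}
In a standard flow, let $(x,y)\in\Sigma_t\cap\Cc$ with $\kappa L(t)\le|x|\le r_0/2$. Let $Y=y/P(x)$ and $\eps(d)=C(e^{-cd}+|x|^{1/2})$.
\begin{enumerate}[\upshape(1)]
\item $h_1-C|x|^{1/2}\le Y\le h_m+C|x|^{1/2}$.
\item If the point is on the $j$th sheet and $\dist(x,\partial\Omega(t))\ge dP(x)$, then $|Y-h_j|\le\eps(d)$.
\item If the point is on the finger $\pm$ and $\dist(x,\Gamma_\mp(t)\cup\{q(t)\})\ge dP(x)$, then $|Y-\mu_\pm|\le\pi/2+\eps(d)$.
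\end{enumerate}
\end{lemma}

\begin{proof}
On the flow, $|(\partial_t-\Delta)(y-h_jP)|\le C|x|^2$. In the region $\kappa L(t)\le|x|\le r_0$, the function
\[
 b=|x|^{9/2}\bigl(2-\kappa^5|t|/|x|^5\bigr)
\]
is comparable to $|x|^{9/2}$, and $(\partial_t-\Delta)b\ge c|x|^{-1/2}$. By \eqref{taylor}, (I1) and (I2), a multiple of $b$ bounds $y-h_mP$ and $h_1P-y$ on the parabolic boundary of the region. This proves (1), in fact for $|x|\le r_0$.

For (2) and (3), we may assume that $d$ is large and that $dP(x)\le|x|$. Let $t'=\max\{t_0,-(2|x|/\kappa)^5\}$. For $t''\in[t',t]$, consider the disc about $x$ of radius
\[
 c\,dP(x)+v(t-t'')/P(x).
\]
If $c$ and $v$ are small, these discs lie in $B(x,|x|/2)$. By \eqref{recede}, in case (2) they stay at distance at least $cdP(x)$ from $\partial\Omega$. In case (3) they stay that far from $\Gamma_\mp\cup\{q\}$. So the sheet, or the finger, has no boundary over them.

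Apply Lemma~\ref{cone-lemma}, in the units of $x$, to the functions $\pm(y-h_jP)$ that are to be bounded above. In the original units these functions are at most $CP(x)$, by (1) and \eqref{taylor}. The source term contributes at most $C|x|^2(t-t')\le C|x|^7$. At time $t'$ the required bound holds by (I2) if $t'=t_0$, and by \eqref{taylor} otherwise.
\end{proof}

\section{A Huygens Principle}\label{huygens-section}

The statements in this section are for $\Gamma_+$. They hold for $\Gamma_-$ with the same proofs. Write $\tau=\tau_+$, and let $D$ be the region swept out by $\Gamma_+$. It is bounded by Lipschitz arcs.

Fix $x_0\in D$ close to the origin, and work in the units of $x_0$, within distance $10\delta\ell$ of $x_0$. Here $\delta\le\eta$ is a small constant. Let $n=N_+(x_0)$. Let $\Kk$ and $\Kk'$ be the cones of vectors that make an angle at most $\vartheta$, respectively $2\vartheta$, with $n$. By \eqref{gradient},
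\begin{equation}\label{local-gradient}
 |\nabla\tau+n|\le C\eta .
\end{equation}
If the corner is nearby, then $n=n_+ +O(\eta)$, while the past trajectory of the corner has direction $\ee_1+O(\eta)$. These directions make an angle close to $\alpha$. Hence for $x\in D$, the cone $x+\Kk'$ stays in $D$ until it crosses $\Gamma_+(t_0)$, and
\begin{equation}\label{upwind}
 \dist\bigl(x+v,\ \Gamma_-(t)\cup\{q(t)\}\bigr)\ge c|v|\qquad\text{for } v\in\Kk',\ t\le\tau(x).
\end{equation}
This is where we use $w>\pi$.

\begin{lemma}\label{huygens}
Let $x\in D$ be within $\delta\ell$ of $x_0$, let $1\le r\le\delta\ell$, and let
\[
 E(r)=C\bigl(r^{1/2}+r^2/\ell+r\ell^{-1/6}\bigr).
\]
\begin{enumerate}[\upshape(1)]
\item If $v\in\Kk$, $|v|\le r$, and $x+v\in D$, then $\tau(x)\le\tau(x+v)+|v|+E(r)$.
\item If $\tau(x)-t_0\ge2r$, there is a $v\in\Kk$ with $|v|=r$ and $\tau(x)\ge\tau(x+v)+r-E(r)$.
\end{enumerate}
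\end{lemma}

\begin{proof}
We may assume that $r$ is large. Let $R=r^{1/2}$, let $\Lambda$ be a large constant, and measure $y$ from $\mu_+$. Let
\[
 \eps=C\bigl(R^{-1}+r/\ell+\ell^{-1/6}\bigr).
\]
Consider the points $x+v$ with $v\in\Kk'$ and $R\le|v|\le3r$, at times before $\tau(x)$. Over them, \eqref{upwind} and Lemma~\ref{heights} show that the finger $+$ satisfies $|y|<\pi/2+\eps$. They also show that its two sheets are within $\eps$ of $\pm\pi/2$ at depth $cR$ or more behind $\Gamma_+$.

(1) We may assume that $|v|\ge2\Lambda R$ and $\tau(x)\ge\tau(x+v)+3R$. Let $\lambda=1+\eps$. Let a point $z(t)$ start from $x+v$ at time $\tau(x+v)+3R$ and move straight toward $x$ with speed $1/\lambda-2/R$. Stop it at time $\tau(x)$ or when $|z-x|=\Lambda R$, whichever happens first. Consider the necks
\[
 \{(x',y):\ |x'-z(t)|=R-\lambda\log\cos(y/\lambda),\ \ |y|\le\pi/2+\eps\}.
\]
They lie over $B(z(t),2R)$. Let $\nu_r>0$ be the radial component of the normal that points away from the axis. The mean curvature in that direction is
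\[
 \nu_r\Bigl(\frac1\lambda-\frac1{|x'-z|}\Bigr),
\]
which strictly exceeds the normal velocity of the neck. By \eqref{local-gradient}, there is initially no point of the finger over $B(z,2R)$. The finger cannot reach the boundary circles of the neck, because of its height. So by the maximum principle it never touches the neck, and $\tau(z(t))\le t$ throughout. In either stopping case we get
\[
 \tau(x)\le\tau(x+v)+CR+\frac{|v|}{1/\lambda-2/R},
\]
which is (1).

(2) Suppose not, and let $t_1=\tau(x)-r+E(r)$. Then $\tau(x+v)>t_1$ for all $v\in\Kk$ with $|v|=r$. In particular $t_1<\tau(x)$. Let $\lambda=1-2\eps$ and
\[
 \rho(t)=r-R-(1/\lambda+2/R)(t-t_1),\qquad t_1\le t\le\tau(x).
\]
If the constant in $E(r)$ is large, then $\rho\ge\Lambda R$ on this interval. Consider the surfaces
\[
 \{(x+v,y):\ |v|=\rho(t)+\lambda\log\cos(y/\lambda),\ \ v\in\Kk,\ |v|\ge\rho(t)-R\}.
\]
They move inward strictly faster than their mean curvature, which is $\nu_r(1/\lambda+1/|v|)$. On them, $|y|\le\pi/2-3\eps$. At time $t_1$ the surface lies at depth at least $cR$, and hence strictly inside the finger.

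Consider a first contact with the finger. It is not at an interior point, by the maximum principle. Up to the time of contact, $\tau(x+v)\ge t$ for all $v\in\Kk$ with $|v|=\rho(t)$. By \eqref{local-gradient}, the edge $|v|=\rho-R$ is then at depth at least $cR$. On the edges $v\in\partial\Kk$, comparison with the point $x+\rho n$ gives
\[
 \tau(x+v)-t\ge\rho\,(\vartheta^2/3-C\eta\vartheta)\ge R,
\]
since $\eta$ is small and $\Lambda$ is large. So all the edges are strictly inside the finger, and there is no contact.

At time $\tau(x)$ we conclude that $\tau(x+\rho n)\ge\tau(x)$, contrary to \eqref{local-gradient}.
\end{proof}

We first apply the lemma at the largest scales.

\begin{proposition}\label{large}
Consider any sequence of standard flows.
\begin{enumerate}[\upshape(1)]
\item If $\rho_i\to0$ and $\Lambda>1$, then the oscillation of $\tau+\phi_+$ on $D\cap\{\rho_i/\Lambda\le|x|\le\Lambda\rho_i\}$ is $o(\rho_i^5)$.
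\item Among tuned flows, uniformly as $t\to0$, we have $\omega_\pm(t)=o(|t|)$, and the polar angle of $q(t)$ tends to $0$. In particular, $a_\pm=o(|t_0|)$ as $t_0\to0$.
\item Suppose that the flows are tuned and that $x_i\in\Gamma_+(t_i)$ tends to $0$. In the units of $x_i$, let $s_i=t_i-t_0$, and suppose that $s_i\to\infty$ and $s_i/\ell_i\to0$. Then the oscillation of $\tau+N_+(x_i)\cdot x$ on $D\cap\{\tau\le t_i\}\cap B(0,s_i)$ is $o(s_i)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Dilate space by $1/\rho_i$ and time by $1/\rho_i^5$. Along a subsequence, the regions $D$ converge away from the origin, and $\tau$ converges to a locally Lipschitz function. If $t_0/\rho_i^5$ is bounded, then by (I2) the initial curves converge to a level curve of $\phi_+$. Otherwise they disappear in the limit.

For $r=\delta'\ell$, we have $E(r)/r\to C\delta'$, and $\delta'$ can be arbitrarily small. So Lemma~\ref{huygens}(1) and \eqref{gradient} show that $|\nabla\tau|\le P$ almost everywhere in the interior of the limit region. Now iterate Lemma~\ref{huygens}(2) and let $\delta'\to0$. From each point we get a curve $\gamma$, with direction within $\vartheta$ of $N_+$, along which $\tau$ decreases at unit rate with respect to $g$-arclength. The curve enters the interior at once, and it continues until it meets the initial curve. It is locally $g$-minimizing, and hence a geodesic.

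If the initial curve is present, then $\gamma$ reaches it, because $\tau$ is bounded below. It does so orthogonally, because $\tau$ is constant there. If the initial curve is absent, then Lemma~\ref{valley}(3) applies. In both cases $\gamma$ is an integral curve of $N_+$, and so $\tau+\phi_+$ is constant along $\gamma$. In the first case, the constant is the value on the initial curve. In the second case it is the value on the valley, by Lemma~\ref{valley}(2) and \eqref{gradient}. Thus $\tau+\phi_+$ is constant in the limit.

(2) By (1), $|\omega_\pm(t)-\omega_\pm(t')|=o(|t|)$ for $t\le t'\le t/2$. Sum over dyadic intervals up to $t_*$, where $\omega$ vanishes. This gives $\omega_\pm(t)=o(|t|)$. By (1) again, $\phi_\pm(q(t))+t=o(|t|)$ for both signs, so the polar angle of $q(t)$ tends to $0$.

(3) Here $t_0\to0$. Dilate space and time by $1/s_i$. By (2) and (I3), the initial curves converge to a line or a ray orthogonal to $\lim N_+(x_i)$. Now argue as in (1), with the Euclidean metric in place of $g$.
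\end{proof}

Since the errors in Lemma~\ref{huygens} are summable, we can now descend to the scale of the fold.

\begin{proposition}\label{small}
Consider tuned flows and points $x_i\in\Gamma_+(t_i)$ with $x_i\to0$ and $N_+(x_i)\to n$. Suppose that $s_i=t_i-t_0\to\infty$ in the units of $x_i$. Then any limit of the functions $\tau-t_i$ in those units, for times up to $0$, satisfies
\begin{equation}\label{sublinear}
 |\tau(x')-\tau(x)+n\cdot(x'-x)|\le C\bigl(1+|x'-x|^{2/3}\bigr)
\end{equation}
for all $x,x'$ in its domain.
\end{proposition}

\begin{proof}
Fix $x$, a large $\rho$, and a small $\delta'$. In the $i$th flow, start from a point $z_0$ that tends to $x$. Use Lemma~\ref{huygens}(2) to define $z_{k+1}=z_k+v_k$, with $|v_k|=r_k=2^k\rho$. Stop at an index $J$ for which $r_J$ is comparable to $\delta'\min\{\ell_i,s_i\}$.

Applying Lemma~\ref{huygens}(1) to $v_k+v_{k+1}\in\Kk$ gives
\[
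 r_k+r_{k+1}\le|v_k+v_{k+1}|+CE(r_k).
\]
So the angle between $v_k$ and $v_{k+1}$ is at most $C(E(r_k)/r_k)^{1/2}$. The sum of these angles is at most
\[
 C\bigl(\rho^{-1/4}+\delta'^{1/2}+\ell_i^{-1/12}\log\ell_i\bigr).
\]
By parts (1) and (3) of Proposition~\ref{large},
\[
 \tau(z_J)-\tau(z_{J+1})\le n\cdot v_J+(C\delta'+o(1))\,r_J .
\]
The left side is at least $r_J-E(r_J)$. So the angle between $v_J$ and $n$ is at most $C\delta'^{1/2}+o(1)$.

Let $i\to\infty$ and then $\delta'\to0$. In the limit we obtain a vector $v$ with
\[
 |v|=\rho,\qquad |v/\rho-n|\le C\rho^{-1/4},\qquad \tau(x+v)\le\tau(x)-\rho+C\rho^{1/2}.
\]
It suffices to prove \eqref{sublinear} when $d=|x'-x|$ is large. Take $\rho=d^{4/3}$, and apply Lemma~\ref{huygens}(1) at $x'$:
\begin{align*}
 \tau(x')&\le\tau(x+v)+|v-(x'-x)|+C\rho^{1/2}\\
 &\le\tau(x)-\frac v\rho\cdot(x'-x)+\frac{d^2}\rho+C\rho^{1/2}\\
 &\le\tau(x)-n\cdot(x'-x)+Cd^{2/3}.
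\end{align*}
Interchanging $x$ and $x'$ completes the proof.
\end{proof}

\section{Uniqueness of the Blowups}\label{blowup-section}

Consider a sequence of tuned flows, which may be constant, and points $(x_i,t_i)$ with $\kappa L(t_i)\le|x_i|\to0$. Shift $t_i$ to time $0$. By (S1)--(S4), a subsequence of the flows converges smoothly in the units of $x_i$. The limit $N_t$, $t\le0$, is properly immersed and has bounded curvature. By Lemma~\ref{heights}, it lies in $\{h_1\le y\le h_m\}$. We call it a {\bf limit flow}.

\begin{theorem}\label{limits}
Every limit flow is one of the following:
\begin{enumerate}[\upshape(1)]
\item a horizontal translate of $M_t$;
\item a horizontal translate of the moving fold $G(n,\mu_\pm)$, where $n=\lim N_\pm(x_i)$, together with a horizontal plane if $m=3$;
\item a possibly empty union of horizontal planes.
\end{enumerate}
\end{theorem}

\begin{proof}
If the initial time stays at a finite distance, then $t_0\to0$. In that case the theorem follows from Proposition~\ref{large}(2), from (I3), and from uniqueness for complete flows of bounded curvature \cite{CY}. So assume that $N_t$ is ancient.

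For $\xi=(v,s)\in\RR^2\times\RR$, the function $J_\xi=\nu\cdot(v-s\vec H)$ solves the Jacobi equation $(\partial_t-\Delta-|A|^2)J=0$. It vanishes identically if and only if the flow is invariant under spacetime translation in the direction $\xi$. Where the flow is a graph $y=u(x,t)$, we have
\[
 J_\xi/\nu_3=-(v\cdot Du+s\,\partial_tu),
\]
and this quotient solves a parabolic equation with no zeroth order term. We call $\{|\nu_3|\le1/2\}$ the {\bf core}.

\begin{claim}\label{core-claim}
If $J_\xi\ge0$ on the core of a component of the flow, then $J_\xi\ge0$ on that component.
\end{claim}

\begin{proof}
Suppose not. Then $J_\xi/|\nu_3|$ has a finite negative infimum on $\{\nu_3\ne0\}$. Translate in space and time along a minimizing sequence, and pass to a limit. There the infimum is attained. By the strong maximum principle, $J_\xi/|\nu_3|$ is a negative constant on the part of $\{\nu_3\neq0\}$ that is connected to that point backward in time. This part contains no points with $|\nu_3|<1/2$, so it is an entire ancient graph. But a bounded ancient function cannot have a constant nonzero directional derivative.
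\end{proof}

A component with empty core thus has $J_\xi\equiv0$ for all $\xi$, so it is a horizontal plane. This gives (3) when $\partial\Omega(t_i)$ goes to infinity. It also accounts for the extra plane in (2).

Now consider the component that has a core. Suppose first that the corner goes to infinity. Then the component has a single fold, with direction $n$, and we let $\Phi=\nu\cdot n$. Suppose next that the corner does not go to infinity. Then there are two folds. By Proposition~\ref{large}(2), their directions are $n=n_+$ and $n=n_-$, and we let $\Phi=\nu\cdot e$. In both cases $\Phi=J_{\xi_0}$, with $\xi_0=(v_0,0)$ and $n\cdot v_0\ne0$ for each fold. By Lemma~\ref{shape} and (S2)--(S4), we can orient the surface so that $\Phi\ge c>0$ on the core. By Claim~\ref{core-claim} and the strong maximum principle, $\Phi>0$ everywhere.

\begin{claim}\label{invariance-claim}
If $\xi=(v,s)$ satisfies $s+n\cdot v=0$ for each fold, then $J_\xi\equiv0$.
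\end{claim}

\begin{proof}
Let $\lambda$ be the least number such that $J_\xi+\lambda\Phi\ge0$ on the core, for all times. By Claim~\ref{core-claim}, the inequality holds everywhere. Translate along a sequence of core points at which $J_\xi+\lambda\Phi\to0$, and pass to a limit. By the strong maximum principle, a component of the limit is invariant in the direction $\xi+\lambda\xi_0$.

That component contains a fold whose arrival time $\tau$ satisfies \eqref{sublinear}, with one of the same vectors $n$. The domain of $\tau$ contains arbitrarily large discs. Invariance gives $(v+\lambda v_0)\cdot\nabla\tau=s$. Integrating along long segments and using \eqref{sublinear}, we get $s+n\cdot(v+\lambda v_0)=0$. Hence $\lambda=0$, and $J_\xi\ge0$. The same holds for $-\xi$.
\end{proof}

If there is one fold, Claim~\ref{invariance-claim} shows that the component is the product of a line and a curve that translates with velocity $-n$. The curve is a grim reaper. By Lemma~\ref{heights}(2), its asymptotic heights are $\mu_\pm\pm\pi/2$. This gives (2).

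If there are two folds, Claim~\ref{invariance-claim} shows that $N=N_0$ is a translator with velocity $-\ee_1/\cos\alpha$, and we know that $\nu\cdot e>0$. By a diagonal argument, the limits of $N$ at infinity are limit flows of types (2) and (3). By Lemma~\ref{heights}(2), the sheets of $N$ tend to the heights $h_j$ deep inside its wedge.

Let $m=2$. Then $N$ is complete and has positive mean curvature, so it is a graphical translator \cite[Theorem 2.2]{HIMW}. The smallest slab containing it has width $\pi$, and its two folds are not parallel. By the classification \cite[Theorem 1.1]{HIMW}, it is a horizontal translate of $M$. It remains to treat $m=3$.

\begin{claim}
If $m=3$, then $N$ is a horizontal translate of $M$.
\end{claim}

\begin{proof}
The following description applies to both $N$ and $M$. Since $\nu\cdot\ee_2>0$, the height is strictly monotone along each slice $\{x_1=\text{const}\}$. Each slice has just two ends, so it is connected.

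The single sheet over the complement of the wedge is decreasing in $x_2$. Its limit as $x_2\to+\infty$ is independent of $x_1$, by (3). For $x_1$ very negative and $x_2>0$, this sheet continues the lowest sheet of the wedge, whose height is close to $-\pi$. Since $y\ge-\pi$, its height tends to $-\pi$ as $x_1\to-\infty$, uniformly in $x_2>0$. The situation for $x_2<0$ is symmetric. It follows that the surface is a graph
\[
 x_2=F(x_1,y),\quad |y|<\pi,\qquad F\to\mp\infty\ \text{ as } y\to\pm\pi .
\]
Moreover, every horizontal plane that occurs in a limit as $x_1\to-\infty$ has height $-\pi$, $0$ or $\pi$. On the corresponding sheets, $F_y$ tends to $-\infty$, $+\infty$ and $-\infty$, respectively. On the limit fold $+$, $F$ is strictly concave in $y$. On the limit fold $-$, it is strictly convex in $y$.

By (S2), a small vertical shift of a horizontal translate of $N$ is tangent to $M$ at $p_*$. If the two surfaces coincide, we are done, since they lie in the same slab. Otherwise the difference of their graph functions has an isolated critical point of nonzero index. Such a point persists under small translations, as in \cite[\S3]{MSTW}. So some translate $N'$ of $N$, with small vertical displacement $\zeta\ne0$, is tangent to $M$. By interchanging the roles of the two surfaces, we may assume that $\zeta>0$.

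Let $f=F_{N'}-F_M$. It is defined on $\RR\times(-\pi+\zeta,\pi)$, it tends to $+\infty$ at both edges, and it satisfies the strong maximum principle. The component of $f^{-1}(0)$ through the tangency is a tree with at least four ends. On each end, $x_1\to+\infty$ or $x_1\to-\infty$.

Consider a sequence of zeros of $f$ with $x_1\to-\infty$, and take limits of both surfaces about the corresponding points. Two limit planes cannot meet, since their heights differ. Thus one of the following occurs.
\begin{itemize}
\item The two folds $+$ meet; or the fold $+$ of $M$ meets the plane $y=\zeta$ of $N'$; or the fold $+$ of $N'$ meets the plane $y=\pi$ of $M$. In these cases $\lim y\ge\zeta$, and $f_y>0$.
\item The two folds $-$ meet; or the fold $-$ of $M$ meets the plane $y=-\pi+\zeta$ of $N'$; or the fold $-$ of $N'$ meets the plane $y=0$ of $M$. In these cases $\lim y\le0$, and $f_y<0$.
\end{itemize}
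So for $x_1$ very negative, $f(x_1,\cdot)$ has at most two zeros. Hence at least two ends of the tree have $x_1\to+\infty$. They bound a region $U$ whose intersection with each set $\{x_1\le R\}$ is relatively compact in the strip.

Choose $R$ so large that, over $\{x_1\ge R-1\}$, the surfaces $M$ and $N'$ are graphs of bounded height functions with small first and second derivatives. Choose a sign for which $\sup_U(\pm f)>0$. By the strong maximum principle, there is a $\lambda>0$ with
\[
 \sup_{U\cap\{x_1\le R\}}(\pm f)<\lambda<\sup_U(\pm f).
\]
Therefore $M$ and $N'\mp\lambda\ee_2$ enclose a solid region contained in $\{x_1>R\}$. So the difference $u$ of their height functions, taken in a suitable order, is bounded and positive on some domain $V\subset\{x_1>R\}$ and vanishes on $\partial V$. It satisfies
\[
 a^{ij}u_{ij}+b\cdot Du-u_1/\cos\alpha=0,\qquad 0<(a^{ij})\le I,\quad|b|\le1/4 .
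\]
The function $\Psi=4x_1+(1+x_2^2)^{1/2}$ is a positive supersolution on $V$, and it tends to infinity at infinity. Hence $u\le\eps\Psi$ for every $\eps>0$, a contradiction.
\end{proof}

This completes the proof of Theorem~\ref{limits}.
\end{proof}

\section{Existence of the Singular Flow}

\begin{proposition}\label{improve}
If $t_0$ is close enough to $0$, then at all times up to $t_*$ every tuned flow satisfies {\rm(S1)}, {\rm(S2)}, {\rm(S3)} and {\rm(S5)} with the bounds halved, and {\rm(S4)} with $3/4$ in place of $1/2$.
\end{proposition}

\begin{proof}
By Lemma~\ref{center} and tuning, $|\omega_{j,I}(t)|\le C|t|$. By Proposition~\ref{large}(2), $\omega_\pm(t)=o(|t|)$. The bound on $|y|$ follows from Lemmas~\ref{center} and~\ref{heights} and the convergence to $\Sigma_*$.

Suppose that one of the other bounds fails along a sequence of tuned flows with $t_0\to0$, at points $(x_i,y_i)$ and times $t_i$. The flows converge to $\Sigma_*$ away from the origin, so by the choice of $r_0$ and $C_1$ these points tend to the origin. By Lemma~\ref{center}, $|x_i|\ge\kappa L(t_i)$ for large $i$. Now take a limit flow and apply Theorem~\ref{limits}.

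Planes and folds satisfy the improved bounds. If the limit is a translate of $M_t$, then the normalization in (S2) places the corner at the image of $p_*$. Also $N_\pm(x_i)\to n_\pm$. So the improved bounds hold in the limit with room to spare, by the choices of $C_0$ and $K$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $t_0$ as in Proposition~\ref{improve}, and so close to $0$ that $\Sigma^0$ satisfies (S1)--(S5). The latter is possible by (I1) and (I3).

Let $U$ be the set of pairs $(a,t)$, with $t_0\le t<0$, such that the flow from $\Sigma^a$ is standard up to time $t$. The conditions are strict inequalities and transversality conditions, and the flow depends continuously on $a$. Hence $U$ is relatively open in $\RR^{2+15m}\times[t_0,0)$, and $\omega$ is a continuous map from $U$ to $\RR^{2+15m}$.

For each $T<0$, we claim that the zero set of $\omega$ in $U\cap\{t\le T\}$ is compact. Indeed, its points correspond to tuned flows. By Proposition~\ref{improve}, their parameters $a=\omega(t_0)$ lie in a compact subset of the box. By (S1) and Lemma~\ref{center}, these flows have uniformly bounded curvature. So any sequence of them has a smoothly convergent subsequence. By Proposition~\ref{improve} again, the limit is standard.

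By homotopy invariance, the Brouwer degree of $\omega(\cdot,t)$ at $0$, on the slice $\{a:(a,t)\in U\}$, is independent of $t$. For $t=t_0$ the map is the identity and the slice contains $0$. So the degree is $1$. Thus for every $t_*<0$ there is a parameter whose flow is tuned with final time $t_*$.

Let $t_*\to0$, and pass to a convergent subsequence of parameters. As in the claim above, the flow $\Sigma_t$ for the limit parameter is smooth and standard on $[t_0,0)$. It is therefore tuned.

Apply Theorem~\ref{limits} to this flow at the points $(q(t),t)$, as $t\to0$. By the normalization in (S2), every limit is $M_s$ itself. Since $P(q(t))^2$ is comparable to $|t|^{8/5}=o(|t|)$, we can also use the base times $t+s_1P(q(t))^2$ for any $s_1>0$. So the convergence holds for all $s\in\RR$. The scale factor $1/P(q(t))$ is comparable to $|t|^{-4/5}$. Undoing the normalization of $M$ gives the convergence stated in Theorem~\ref{main}.

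Assertions (i) and (ii) follow from (S1), (S2), and Lemmas~\ref{center} and~\ref{heights}. Finally, the discs $B(0,\kappa L(t))$ exhaust the plane under parabolic rescaling about the origin. By \eqref{taylor}, the $m$ sheets over them converge to $\{y=0\}$. This proves (iii).
\end{proof}

\end{document}
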